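\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\X}{\mathcal X}
\newcommand{\Op}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\jj}{\mathbf j}
\newcommand{\hW}{\widehat W}
\newcommand{\vk}{\varkappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
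\renewcommand{\Re}{\operatorname{Re}}

\title[Critical well-posedness for Landau--Lifshitz]{Scaling-critical well-posedness for the one-dimensional Landau--Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Landau--Lifshitz equation, with arbitrary anisotropy, is globally well-posed in $H^s$ for $\frac12\leq s\leq 1$, on both the line and the circle. This includes large data at the scaling-critical regularity $s=\frac12$. Uniqueness is unconditional; in particular, weak solutions of bounded energy are unique. In the isotropic case we obtain well-posedness of the Schr\"odinger map equation in $H^{1/2}$ and of the binormal flow in $H^{3/2}$, even though the gauge-equivalent cubic NLS is ill-posed in $H^{-1/2}$. On the circle, this threshold is optimal by a theorem of Jerrard and Smets.

The proof uses the method of commuting flows, together with a one-parameter family of microscopic conservation laws whose densities are pointwise non-negative. Uniqueness comes from showing that the regularized flows carry weak solutions to weak solutions.
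\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\M$ be the line $\R$ or the circle $\T=\R/\mathbb Z$. We study maps $m\colon\R\times\M\to\Sph\subset\R^3$ that solve the Landau--Lifshitz equation
\begin{equation}\label{LL}\tag{LL}
\frac{d}{dt}m=m\times(m''-Jm),\qquad J=\diag(J_1,J_2,J_3).
\end{equation}
Primes denote spatial derivatives. Adding a multiple of the identity to the anisotropy matrix $J$ does not change the equation, so we assume that $\min_i J_i=0$.

A functional $G$ generates the flow $\frac d{dt}m=-m\times\frac{\delta G}{\delta m}$. In this sense, \eqref{LL} is generated by the energy
\[
H(m):=\tfrac12\int_\M |m'|^2+m\cdot Jm\,dx .
\]
When $J=0$, it is known as the Heisenberg model or the Schr\"odinger map equation. It is completely integrable, as shown in \cite{Tak} for $J=0$ and in \cite{Skl} for general $J$; see also \cite{FT}.

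The rescaling $m(\lambda^2t,\lambda x)$ replaces $J$ by $\lambda^2J$ and preserves the $\dot H^{1/2}(\R)$ seminorm. Thus $s=\frac12$ is the critical regularity. We work in the spaces
\[
\X^s:=\bigl\{m\colon\M\to\Sph\ :\ m'\in H^{s-1}(\M),\ J^{1/2}m\in L^2(\M)\bigr\},
\]
with the metric
\[
\|m-\tilde m\|_{L^2(0,1)}+\|m'-\tilde m'\|_{H^{s-1}}+\|J^{1/2}(m-\tilde m)\|_{L^2}.
\]
On the circle, $\X^s=H^s(\T;\Sph)$. On the line, $\X^1$ is the full energy space; it contains domain walls and, when $\dim\ker J\geq2$, maps with no limit at infinity.

The exponent $\frac12$ is also the one at which the equation begins to make sense. For $m\in H^{1/2}_\loc$, we define the current $\jj(m)=m\times m'$ by $\langle\varphi,\jj(m)\rangle:=\langle m',\varphi\times m\rangle$, and we set
\[
F(m):=\p_x\jj(m)-m\times Jm.
\]
A \emph{weak solution} on an interval $I$ is a locally bounded map $m\colon I\to\X^{1/2}$ that is continuous into $L^2_\loc$ and satisfies $\p_tm=F(m)$ in the sense of distributions.

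\begin{thrm}[Global well-posedness]\label{T:main}
Fix $J$ and $\frac12\leq s\leq1$. For every $m_0\in\X^s$ there is exactly one weak solution $m\in C(\R;\X^s)$ of \eqref{LL} with $m(0)=m_0$. Its orbit is bounded in $\X^s$, and the map $(t,m_0)\mapsto m(t)$ is jointly continuous from $\R\times\X^s$ to $\X^s$. When $s=1$, the energy is conserved.
\end{thrm}

\begin{thrm}[Unconditional uniqueness]\label{T:uniq}
Let $m$ be a weak solution on an interval $I\ni0$. Suppose that $m\in C(I;\X^{1/2})$, or that $m$ is locally bounded in $\X^s$ for some $s\in(\frac12,1]$. Then $m$ is the solution of Theorem~\ref{T:main} with initial data $m(0)$.
\end{thrm}

In particular, our flow extends the classical one, and every weak solution of locally bounded energy conserves its energy.

When $J=0$, equation \eqref{LL} governs the unit tangent of a vortex filament in the local induction approximation.

\begin{cor}[Binormal flow]\label{C:bf}
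Let $J=0$ and let $\gamma_0\colon\R\to\R^3$ be a curve with $\gamma_0'\in\X^{1/2}$. There is exactly one continuous $\gamma\colon\R\times\R\to\R^3$ with $\gamma(0)=\gamma_0$ and $\gamma'\in C(\R;\X^{1/2})$ that solves $\p_t\gamma=\gamma'\times\gamma''$ in the sense of distributions. This applies, in particular, to every closed arclength-parametrized curve of class $H^{3/2}$.
\end{cor}

For $J=0$ on the circle, the threshold $s=\frac12$ cannot be lowered. Jerrard and Smets \cite{JS} constructed smooth data that converge weakly in $H^{1/2}(\T)$ to a smooth limit, but whose solutions do not converge to the corresponding solution, even as distributions. Such data converge strongly in $H^s(\T)$ for every $s<\frac12$. We do not prove ill-posedness below $s=\frac12$ for $J\neq0$ or on the line.

We now review the earlier well-posedness theory. In the isotropic case, global weak solutions of finite energy go back to \cite{SSB}, and global smooth solutions on the circle to \cite{ZGT}; see \cite{RRS} for more general targets. The Hasimoto transform \cite{Has} converts the isotropic equation into the focusing cubic NLS, with a loss of one derivative. Combined with Strichartz estimates, it yields a flow on the energy space of the line \cite{CSU,NSVZ}. Jerrard and Smets \cite{JS} considered periodic weak solutions in $L^\infty_tH^{1/2}$ and proved a stability estimate, modulo translations, when one of the two solutions being compared is much more regular.

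Less is known in the presence of anisotropy. De~Laire and Gravejat treated the easy-plane equation in the energy space, locally in time and for maps avoiding the poles \cite{dLG1}. For general $J$ they developed a local theory at higher regularity \cite{dLG2}. To our knowledge, uniqueness and continuous dependence for general $J$ were open even in the energy space.

The work closest to ours is that of Harrop-Griffiths, Killip, and Vi\c san \cite{HKV}, who proved that the cubic NLS is well-posed in $H^\sigma(\R)$ for all $\sigma>-\frac12$. One may expect the case $J=0$, $\M=\R$, $s>\frac12$ of the existence and continuity statements above to be accessible from their theorem via the Hasimoto transform. The endpoint cannot be reached in this way, because NLS exhibits norm inflation in $H^{-1/2}$; see \cite{Kish,Oh} and \cite[Appendix~A]{HKV}. Nor is such a reduction available for general $J$.

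Large-data well-posedness at critical regularity is known for a few other integrable models. These include the derivative NLS \cite{HKNV} and the half-wave maps equation \cite{GL}, for which $H^{1/2}$ is the energy space.

\subsection{Outline of the proof}
We follow the method of commuting flows of Killip and Vi\c san \cite{KV}. From \cite{HKV} we take the idea of organizing it around a coercive microscopic conservation law built from the Green's function of the Lax operator, and of using the same density to establish tightness.

Section~\ref{S:2} collects preliminaries. In Section~\ref{S:3} we solve the Riccati form of Sklyanin's spectral problem,
\[
p'=Wm-(Wm\cdot p)p,\qquad W=\sqrt{\kappa^2-J},\qquad p\colon\M\to\Sph .
\]
For $J=0$ this is the bicycle equation, whose connection with the filament flow is studied in \cite{BLPT}. Solving it requires only that $m$ have small mean oscillation at scale $1/\kappa$. This holds for any $m\in\X^{1/2}$ once $\kappa$ is large.

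The conserved density, introduced in Section~\ref{S:4}, is
\[
\rho=\kappa-Wm\cdot p=\tfrac1{2\kappa}\bigl(|Wm-\kappa p|^2+m\cdot Jm\bigr).
\]
Its integral $\alpha(\kappa)$ measures the distance from $m$ to maps that are smooth at scale $1/\kappa$. Integrating in $\kappa$, as in \cite{KVZ,KT}, we recover the $H^{1/2}$ norm with no logarithmic loss. This is what makes the endpoint accessible. The regularized flows are those generated by $\kappa\alpha(\kappa)$.

Section~\ref{S:5} shows that the regularized flows commute with every weak solution under consideration. We mollify the solution and estimate the curvature of the mollified Lax pair in $L^1$, in the spirit of Constantin, E, and Titi \cite{CET}. We then show that this defect obeys a linear equation along the regularized flow. A different use of the Green's function to prove unconditional uniqueness, for KdV, appears in \cite{CKV}.

In Section~\ref{S:6} we show that the difference flows converge to the identity. Since $\jj$ is continuous on $H^{1/2}_\loc$, no local smoothing is needed, and so the circle can be treated together with the line. Section~\ref{S:7} deals with tightness and Section~\ref{S:8} completes the proofs.

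\section{Notation and preliminary estimates}\label{S:2}

Functions on $\T$ are regarded as periodic functions on $\R$. Norms and integrals with no stated domain are taken over $\M$, convolutions are taken over $\R$, and test functions $\varphi$ belong to $C_c^\infty(\R;\R^3)$. Implicit constants may depend on $J$ and $s$. The dot and cross products are extended bilinearly to $\C^3$. We often use the Jacobi identity in the form
\begin{equation}\label{Jacobi}
(x\times y)\times z=(x\times z)\times y+x\times(y\times z).
\end{equation}

\subsection{Equicontinuity}
For $K\geq1$, let $\|f\|_{H^\sigma_K}^2:=\int(K^2+\xi^2)^\sigma|\hat f(\xi)|^2\,d\xi$, with a sum in place of the integral on $\T$. For measurable $m\colon\M\to\Sph$, define
\begin{align*}
\beta(\kappa;m)&:=\kappa\|m'\|_{H^{-1}_\kappa}^2+\kappa^{-1}\!\int m\cdot Jm\,dx,\\
\omega_s(K;m)&:=\|m'\|_{H^{s-1}_K}^2+K^{2s-2}\!\int m\cdot Jm\,dx,
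\end{align*}
and write $\omega:=\omega_{1/2}$. Comparing Fourier multipliers, we see that $\beta(\kappa;m)\leq\omega(K;m)$ for $\kappa\geq K$, that $\kappa\beta(\kappa;m)$ increases to $2H(m)$ as $\kappa\to\infty$, and that
\begin{gather}
\omega_s(K;m)\approx\int_K^\infty\kappa^{2s-1}\beta(\kappa;m)\,\tfrac{d\kappa}\kappa\qquad\text{for }\tfrac12\leq s<1,\label{equiv}\\
\|f'\|^2_{H^{-1/2}_K}\approx\int_{|h|<1/K}\|f(\cdot+h)-f\|_{L^2}^2\,\tfrac{dh}{h^2}.\label{Gagliardo}
\end{gather}

\begin{defn}
A set $Q\subset\X^{1/2}$ is \emph{admissible} if $\sup_{m\in Q}\omega(K;m)\to0$ as $K\to\infty$. A weak solution is \emph{admissible} if it maps compact time intervals to admissible sets.
\end{defn}

Compact subsets of $\X^{1/2}$ are admissible. So are bounded subsets of $\X^s$ with $s>\frac12$, because $\omega(K;m)\leq K^{1-2s}\omega_s(1;m)$. Hence the solutions in Theorem~\ref{T:uniq} are admissible.

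An admissible set is bounded and equicontinuous in $H^{1/2}_\loc$, and therefore precompact there. By lower semicontinuity, its closure is again admissible. On this closure, the topologies of $H^{1/2}_\loc$, of $L^2_\loc$, and of distributions coincide. Finally, for each $\varphi$, the map $m\mapsto\langle\varphi,F(m)\rangle$ is Lipschitz on bounded subsets of $H^{1/2}_\loc$.

\subsection{Mollification}
Fix a real $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta^2=1$, and let $\eta_\eps(x):=\eps^{-1}\zeta(x/\eps)^2$ for $0<\eps\leq\frac14$. By Plancherel,
\begin{equation}\label{moll conv}
\|m-\eta_\eps*m\|_{H^{1/2}}^2\lesssim\omega(\eps^{-1};m).
\end{equation}

\begin{lem}\label{L:moll}
Let $m\in\X^{1/2}$, $m^\eps:=\eta_\eps*m$, and $j^\eps:=\eta_\eps*\jj(m)$. Each of the functions
\begin{gather*}
1-|m^\eps|^2,\qquad m^\eps\times Jm^\eps-\eta_\eps*(m\times Jm),\\
j^\eps-m^\eps\times(m^\eps)',\qquad (m^\eps)'+m^\eps\times j^\eps
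\end{gather*}
has $L^1$ norm $\lesssim\omega(\eps^{-1};m)$.
\end{lem}

\begin{proof}
Let $I_x=[x-2\eps,x+2\eps]$ and
\[
D(x):=\eps^{-1}\iint_{I_x\times I_x}\frac{|m(y)-m(z)|^2}{|y-z|^2}\,dy\,dz.
\]
By Fubini and \eqref{Gagliardo}, $\|D\|_{L^1}\lesssim\omega(\eps^{-1};m)$. We will bound all four functions pointwise by $D$.

As $|m|=1$, the first function is
\[
\sigma(x)=\tfrac12\iint\eta_\eps(x-y)\eta_\eps(x-z)|m(y)-m(z)|^2\,dy\,dz.
\]
Thus $\eps^{-1}\sigma+|\sigma'|\lesssim D$. Writing $f(y)=m(y)-m^\eps(x)$, the second function equals $-\int\eta_\eps(x-y)f\times Jf\,dy$, which is $O(\sigma)$.

Let $u(y)=\zeta(\frac{x-y}\eps)f(y)$. The third function is
\[
r(x)=\int\eta_\eps(x-y)\,f\times f'\,dy=\eps^{-1}\int u\times u'\,dy,
\]
where the integrals are duality pairings. Consequently,
\[
|r(x)|\lesssim\eps^{-1}\iint_{\R^2}\frac{|u(y)-u(z)|^2}{|y-z|^2}\,dy\,dz\lesssim D(x)+\eps^{-2}\int_{I_x}|f|^2\,dy\lesssim D(x).
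\]
The last function equals $\sigma(m^\eps)'-\frac12\sigma'm^\eps+m^\eps\times r$, and $|(m^\eps)'|\lesssim\eps^{-1}$.
\end{proof}

\subsection{A Gronwall inequality}
Let $k_\kappa(x):=e^{-\kappa|x|/2}$ and $\K f:=f+k_\kappa*f$. If $D(\tau,x)\geq0$ is bounded and $D_0(x)\geq0$, then iteration shows that
\begin{equation}\label{Gronwall}
D(\tau)\leq D_0+C\int_0^\tau\K D(\tau')\,d\tau'\qtq{implies}D(\tau)\leq e^{C\tau\K}D_0 .
\end{equation}
The operator $e^{C\tau\K}$ is convolution with a finite positive measure. It is therefore bounded on $L^1(\M)$ and $L^2(\M)$, and it preserves convergence in $L^2_\loc$ of uniformly bounded sequences.

\section{The diagonal Green's function}\label{S:3}

Fix a small absolute constant $\delta_0>0$, and then $K_J\geq1$ with $\|J\|\leq\delta_0K_J^2$. From now on, all spectral parameters are at least $K_J$. Set
\[
W=W_\kappa:=\sqrt{\kappa^2-J}=\diag(w_1,w_2,w_3),\qquad \hW:=\diag(w_2w_3,w_1w_3,w_1w_2).
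\]
Since $0\leq\kappa-w_i\leq J_i/\kappa$, we have
\begin{equation}\label{W-k}
\|W-\kappa\|\leq\delta_0\kappa\qtq{and}|(W-\kappa)x|\leq\kappa^{-1}|Jx|\leq|J^{1/2}x|.
\end{equation}
The following identities hold for $x,y\in\C^3$:
\begin{gather}
Wx\times Wy=\hW(x\times y),\qquad W(Wx\times y)=x\times\hW y,\label{I12}\\
Wx\times\hW x=W(x\times Jx),\label{I3}\\
W(\hW x\times y)-\hW(Wx\times y)+J(x\times Wy)+Wy\times Jx=0.\label{I4}
\end{gather}
They are checked componentwise, using $w_i^2+J_i=\kappa^2$. For example, the first component of the left side of \eqref{I4} is
\[
w_3x_2y_3\,(w_1^2+J_1-w_2^2-J_2)-w_2x_3y_2\,(w_1^2+J_1-w_3^2-J_3).
\]

Mollified maps do not take values in the sphere, so in this section we allow $m\in L^\infty(\M;\R^3)$. Define
\[
\osc_\kappa(m):=\inf_g\,\sup_{x}\int_x^{x+1/\kappa}|g'|+\kappa|m-g|\,dy,
\]
where the infimum is over locally absolutely continuous $g\colon\M\to\Sph$. Then
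\begin{equation}\label{osc Lip}
|\osc_\kappa(m)-\osc_\kappa(\tilde m)|\leq\min\bigl\{\|m-\tilde m\|_{L^\infty},\ \kappa^{1/2}\|m-\tilde m\|_{L^2}\bigr\}.
\end{equation}
In particular, the translation-invariant set
\[
\Op_\kappa:=\{m:\|m\|_{L^\infty}<2,\ \osc_\kappa(m)<\delta_0\}
\]
is open in $L^\infty$. We call $g$ a \emph{comparison map} for $m$ if the supremum above is less than $\delta_0$. We always write $v:=Wm$.

\begin{prop}\label{P:p}
For $m\in\Op_\kappa$, there is a unique Lipschitz map $p\colon\M\to\Sph$ such that
\begin{equation}\label{p eq}
p'=v-(v\cdot p)p\qtq{and}\int_y^xv\cdot p\geq\tfrac\kappa2(x-y)-1\quad\text{for all }y<x.
\end{equation}
If $g$ is a comparison map and $f:=|g'|+|v-\kappa g|$, then
\begin{equation}\label{p-g}
|p-g|\leq k_\kappa*f\lesssim\delta_0 .
\end{equation}
The map $m\mapsto p$ is smooth from $\Op_\kappa$ to $W^{1,\infty}$ and commutes with translations. Moreover, the solutions associated to $m,\tilde m\in\Op_\kappa$ satisfy
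\begin{equation}\label{p Lip}
|p-\tilde p|\lesssim\kappa\,k_\kappa*|m-\tilde m|.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{W-k}, the integral of $f$ over any interval of length $1/\kappa$ is at most $3\delta_0$. Hence $k_\kappa*f\lesssim\delta_0$.

Let $p$ be any sphere-valued solution of the differential equation and set $d=|p-g|$. Then $g\cdot p=1-\frac12d^2$ and
\[
(g\cdot p)'=g'\cdot(p-g)+\kappa\bigl(1-(g\cdot p)^2\bigr)+(v-\kappa g)\cdot\bigl(g-(g\cdot p)p\bigr).
\]
As $|g-(g\cdot p)p|^2=1-(g\cdot p)^2=d^2(1-\frac14d^2)$, we obtain
\begin{equation}\label{d ineq}
d'\leq-\kappa\bigl(1-\tfrac14d^2\bigr)d+f .
\end{equation}
Now solve forward from $p(x_0)=g(x_0)$; the equation preserves the sphere. By \eqref{d ineq} and a continuity argument, $d\leq k_\kappa*f$ on $[x_0,\infty)$. Sending $x_0\to-\infty$ along a subsequence, we obtain a solution on $\R$ that obeys \eqref{p-g}. It satisfies the inequality in \eqref{p eq} because $v\cdot p\geq\kappa(1-\frac12d^2)-f$.

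If $p$ and $\tilde p$ solve the differential equation with the same $v$, then
\[
\bigl(|p-\tilde p|^2\bigr)'=-(v\cdot p+v\cdot\tilde p)\,|p-\tilde p|^2 .
\]
For different coefficients $v$ and $\tilde v$, the same computation gives
\[
|p-\tilde p|'\leq-\tfrac12(v\cdot p+\tilde v\cdot\tilde p)\,|p-\tilde p|+2|v-\tilde v|.
\]
Integrating from $-\infty$ and using \eqref{p eq} yields \eqref{p Lip}. This also proves uniqueness, and so translation covariance and, on $\T$, periodicity.

For smoothness, we apply the implicit function theorem to the polynomial map
\[
L^\infty\times W^{1,\infty}\ni(m,p)\mapsto p'-v+(v\cdot p)p\in L^\infty,
\]
without constraining $|p|$. Its derivative in $p$ is $u\mapsto u'+(v\cdot p)u+(v\cdot u)p$. Any solution of the associated homogeneous equation satisfies
\[
(p\cdot u)'=-2(v\cdot p)(p\cdot u)\qtq{and}|u|'\leq-(v\cdot p)|u|+|v|\,|p\cdot u|.
\]
By \eqref{p eq}, it follows that $|u(x)|\lesssim e^{-\kappa(x-y)/2}|u(y)|$ for $y<x$. Thus the derivative is an isomorphism from $W^{1,\infty}$ to $L^\infty$. By \eqref{p Lip} and the equation, $m\mapsto p$ is continuous into $W^{1,\infty}$, so it agrees locally with the smooth branch given by the implicit function theorem.
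\end{proof}

Reflecting in $x$, we obtain a second map $q\colon\M\to\Sph$ that solves
\begin{equation}\label{q eq}
q'=-v+(v\cdot q)q
\end{equation}
and obeys the same estimates as $p$. In particular, $|p-q|\lesssim\delta_0$. We define
\begin{equation}\label{n def}
a:=\frac{p+q}{1+p\cdot q},\qquad b:=\frac{p\times q}{1+p\cdot q},\qquad n:=a+ib .
\end{equation}
The points $p$ and $-q$ represent the directions of the two Jost solutions of the Lax equation $\psi'=\frac12\sum_iv_i\sigma_i\psi$, where $\sigma_i$ are the Pauli matrices. The vector $n$ encodes the Green's function on the diagonal. We will not need this interpretation.

Note that $n\cdot n=1$ and $|a-p|+|b|\lesssim|p-q|$. From the equations for $p$ and $q$,
\begin{gather}
(1+p\cdot q)'=(v\cdot q-v\cdot p)(1+p\cdot q),\label{pq'}\\
(p+q)'=(v\cdot q)q-(v\cdot p)p,\qquad (p\times q)'=v\times(p+q)+(v\cdot q-v\cdot p)\,p\times q.\notag
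\end{gather}
Therefore,
\begin{equation}\label{n eq}
a'=-v\times b\qtq{and}b'=v\times a,\qtq{that is,}n'=iv\times n.
\end{equation}

\begin{lem}\label{L:dich}
Let $m\in\Op_\kappa$. Suppose that $z\in W^{1,\infty}(\R;\C^3)$ satisfies $z\cdot n=0$ and $z'=iv\times z+G$. Then $|z|\lesssim k_\kappa*|G|$.
\end{lem}

\begin{proof}
Let $(e_1,e_2)$ be an orthonormal frame that is parallel along $p\colon\R\to\Sph$, with $e_1\times e_2=p$. Set $\ell_+=e_1+ie_2$. Then $\ell_+'=-(v\cdot\ell_+)p$ and $iv\times\ell_+=(v\cdot p)\ell_+-(v\cdot\ell_+)p$. Define $\ell_-=\tilde e_1-i\tilde e_2$ from a parallel frame along $q$. We find that
\[
\ell_+'=iv\times\ell_+-(v\cdot p)\ell_+\qtq{and}\ell_-'=iv\times\ell_-+(v\cdot q)\ell_- .
\]
Hence
\[
(z\cdot\ell_+)'=-(v\cdot p)\,z\cdot\ell_++G\cdot\ell_+\qtq{and}(z\cdot\ell_-)'=(v\cdot q)\,z\cdot\ell_-+G\cdot\ell_- .
\]
Integrating the first equation from $-\infty$ and the second from $+\infty$ gives $|z\cdot\ell_+|+|z\cdot\ell_-|\lesssim k_\kappa*|G|$. Up to errors of size $O(\delta_0)$, we have $n=p$ and $\ell_-$ is a unimodular multiple of $\overline{\ell_+}$. Thus $|z|\lesssim|z\cdot n|+|z\cdot\ell_+|+|z\cdot\ell_-|$.
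\end{proof}

\section{Conservation laws and regularized flows}\label{S:4}

For sphere-valued $m\in\Op_\kappa$, we define
\[
\rho:=\kappa-v\cdot p,\qquad\tilde\rho:=\kappa-v\cdot q,\qtq{and}\alpha(\kappa;m):=\int\rho\,dx.
\]
Since $|v|^2=\kappa^2-m\cdot Jm$, we have
\begin{equation}\label{rho}
\rho=\frac{|v-\kappa p|^2+m\cdot Jm}{2\kappa}\approx\kappa|m-p|^2+\kappa^{-1}m\cdot Jm,
\end{equation}
where the second step uses \eqref{W-k}. Moreover, $p'$ is the component of $v-\kappa p$ orthogonal to $p$, and so
\begin{equation}\label{p'}
|p'|^2\leq|v-\kappa p|^2\leq2\kappa\rho .
\end{equation}
The same relations hold for $q$ and $\tilde\rho$.

\begin{lem}[Coercivity]\label{L:coercive}
There are constants $C_0\geq1$ and $\delta_1>0$ such that the following hold for all measurable $m\colon\M\to\Sph$.
\begin{enumerate}
\item If $m\in\Op_\kappa$, then $\beta(\kappa;m)\leq C_0\alpha(\kappa;m)$.
\item If $\beta(\kappa;m)\leq\delta_1$, then $\osc_\kappa(m)\leq\frac12\delta_0$ and $\int\rho+\tilde\rho\,dx\leq C_0\beta(\kappa;m)$. Furthermore, with $g_0:=\kappa^2(\kappa^2-\p_x^2)^{-1}m$,
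\begin{equation}\label{majorant}
\sqrt\rho\lesssim_\kappa\K\bigl(|m-g_0|+|g_0'|+|J^{1/2}m|\bigr).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{rho}, \eqref{p'}, and
\[
\|m'\|_{H^{-1}_\kappa}\leq\|m-p\|_{L^2}+\kappa^{-1}\|p'\|_{L^2}.
\]

For part (2), we mollify and project onto the sphere, as in \cite{SU}. By Plancherel,
\[
\kappa\|m-g_0\|_{L^2}^2+\kappa^{-1}\|g_0'\|_{L^2}^2=\kappa\|m'\|^2_{H^{-1}_\kappa}\leq\beta(\kappa;m).
\]
Hence, for every $x$,
\[
\bigl||g_0(x)|-1\bigr|\leq\int_x^{x+1/\kappa}|g_0'|+\kappa|m-g_0|\,dy\lesssim\delta_1^{1/2}.
\]
For $\delta_1$ small, $g:=g_0/|g_0|$ therefore satisfies $|g'|\leq2|g_0'|$ and $|m-g|\leq2|m-g_0|$. This gives the bound on $\osc_\kappa(m)$. By \eqref{p-g} and \eqref{W-k},
\[
|m-p|+|m-q|\lesssim|m-g_0|+k_\kappa*\bigl(|g_0'|+\kappa|m-g_0|+|J^{1/2}m|\bigr).
\]
The remaining claims follow from this, \eqref{rho}, and $\|k_\kappa\|_{L^1(\R)}=4/\kappa$.
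\end{proof}

For $K\geq K_J$, let $\B_K$ denote the set of measurable $m\colon\M\to\Sph$ such that
\[
\beta(\kappa;m)\leq\delta_1\qtq{and}\alpha(\kappa;m)\leq\tfrac{\delta_1}{2C_0}\qtq{for all}\kappa\geq K.
\]
By Lemma~\ref{L:coercive}, every admissible set is contained in some $\B_K$. By that lemma and \eqref{equiv},
\begin{equation}\label{alpha norm}
\omega_s(L;m)\approx\int_L^\infty\kappa^{2s-1}\alpha(\kappa;m)\,\tfrac{d\kappa}\kappa\qtq{for}m\in\B_K,\ L\geq K,\ \tfrac12\leq s<1.
\end{equation}
The set $\B_K$ is closed in $L^2_\loc$, and $\alpha(\kappa;\cdot)$ is lower semicontinuous on it for each $\kappa\geq K$. Indeed, $\beta$ is lower semicontinuous, so any limit point lies in $\Op_\kappa$. Then \eqref{p Lip} shows that the densities $\rho\geq0$ converge in $L^1_\loc$.

\begin{lem}\label{L:energy}
If $m\in\X^1$, then $\kappa\alpha(\kappa;m)\to H(m)$ as $\kappa\to\infty$.
\end{lem}

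\begin{proof}
By \eqref{rho}, we must show that $\|v-\kappa p\|_{L^2}\to\|m'\|_{L^2}$. For large $\kappa$, we may take $g=m$ as the comparison map. Then $\|v-\kappa m\|_{L^2}\to0$ by \eqref{W-k}, so $\|f\|_{L^2}\to\|m'\|_{L^2}$. By \eqref{p-g}, the function $d=|p-m|$ tends to zero in both $L^2$ and $L^\infty$.

Multiplying \eqref{d ineq} by $d$ and integrating gives $\kappa\|d\|_{L^2}\leq(1+o(1))\|f\|_{L^2}$. Thus $\limsup\|v-\kappa p\|_{L^2}\leq\|m'\|_{L^2}$. On the other hand, $p'\to m'$ as distributions, so \eqref{p'} yields $\|m'\|_{L^2}\leq\liminf\|v-\kappa p\|_{L^2}$.
\end{proof}

\subsection{The regularized flows}
Consider the differential equation
\begin{equation}\label{flow}
\frac d{d\tau}m=Y_\kappa(m):=m\times W_\kappa a_\kappa
\end{equation}
on $\Op_\kappa$; the subscripts record the spectral parameter. We will see in \eqref{variation} that this is the flow generated by $\alpha(\kappa)$. In view of Lemma~\ref{L:energy}, we expect it to approximate \eqref{LL} when $\tau=\kappa t$.

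By Proposition~\ref{P:p}, the map $Y_\kappa\colon\Op_\kappa\to L^\infty$ is smooth and bounded, and
\[
|Y_\kappa(m)-Y_\kappa(\tilde m)|\lesssim_\kappa\K|m-\tilde m|.
\]
Thus \eqref{flow} defines a smooth local flow $\Psi_\kappa^\tau$ on $\Op_\kappa$, which commutes with translations and preserves $|m(x)|$. A solution can be continued for as long as $\osc_\kappa$ stays below a fixed constant less than $\delta_0$. By \eqref{Gronwall}, while the solutions exist,
\begin{align}
|\Psi_\kappa^\tau m-\Psi_\kappa^\tau\tilde m|&\leq e^{C_\kappa|\tau|\K}|m-\tilde m|,\label{flow Lip}\\
|\Psi_\kappa^\tau m-m|&\leq|\tau|e^{C_\kappa|\tau|\K}|Y_\kappa(m)|.\label{flow disp}
\end{align}

\begin{lem}[Microscopic conservation law]\label{L:micro}
Let $m(\tau)\in\Op_\kappa\cap\Op_\vk$ be a sphere-valued solution of \eqref{flow}. Then $\p_\tau\rho_\vk+\p_x\mathfrak j=0$, where
\[
\mathfrak j:=\frac{\hW_\kappa b_\kappa\cdot W_\vk a_\vk+W_\kappa a_\kappa\cdot\hW_\vk b_\vk}{\kappa^2-\vk^2}-\frac{q_\vk\cdot\p_\tau p_\vk}{1+p_\vk\cdot q_\vk}
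\]
and the first term is omitted if $\kappa=\vk$. Moreover, $|\mathfrak j|\lesssim_{\kappa,\vk}|p_\kappa-q_\kappa|+|p_\vk-q_\vk|$.
\end{lem}

\begin{proof}
Let an overdot denote $\p_\tau$, and suppress the subscript $\vk$ for the moment. Differentiating \eqref{p eq} gives
\[
\dot p'=\dot v-(\dot v\cdot p)p-(v\cdot\dot p)p-(v\cdot p)\dot p .
\]
Combining this with \eqref{q eq} and \eqref{pq'}, we get
\[
\Bigl(\frac{q\cdot\dot p}{1+p\cdot q}\Bigr)'=-v\cdot\dot p+\dot v\cdot\frac{q-(p\cdot q)p}{1+p\cdot q}=-v\cdot\dot p+\dot v\cdot(a-p).
\]
In other words,
\begin{equation}\label{variation}
\dot\rho=-\dot m\cdot Wa+\Bigl(\frac{q\cdot\dot p}{1+p\cdot q}\Bigr)'.
\end{equation}

Write $h=Wa$ and $l=\hW b$. Under \eqref{flow}, we have $\dot m\cdot h_\vk=m\cdot(h_\kappa\times h_\vk)$, which vanishes if $\kappa=\vk$. By \eqref{n eq} and \eqref{I12},
\[
h'=-m\times l\qtq{and}l'=W^2m\times h.
\]
Therefore,
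\[
(l_\kappa\cdot h_\vk+h_\kappa\cdot l_\vk)'=(W_\kappa^2m-W_\vk^2m)\cdot(h_\kappa\times h_\vk)=(\kappa^2-\vk^2)\,m\cdot(h_\kappa\times h_\vk).
\]
This proves the conservation law. The bound on $\mathfrak j$ follows from $|b|\lesssim|p-q|$, the identity $q\cdot\dot p=(q-p)\cdot\dot p$, and the bound $|\dot p|\lesssim_{\kappa,\vk}1$ provided by \eqref{p Lip}.
\end{proof}

\begin{prop}[Global regularized flows]\label{P:flow}
Let $m\in\B_K$ and $\kappa\geq K$. Then $\Psi_\kappa^\tau m$ exists for all $\tau\in\R$, remains in $\B_K$, and conserves $\alpha(\vk)$ for every $\vk\geq K$. Consequently, if $Q\subset\B_K$ is admissible, then so is
\[
Q^*:=\{\Psi_\kappa^\tau m:\ m\in Q,\ \kappa\geq K,\ \tau\in\R\}.
\]
\end{prop}

\begin{proof}
Fix $\vk\geq K$ and consider the maximal interval on which $m(\tau)=\Psi^\tau_\kappa m$ exists and lies in $\Op_\kappa\cap\Op_\vk$. We claim that $\alpha(\vk)$ is constant on this interval. On the circle, this is immediate from Lemma~\ref{L:micro}.

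On the line, Lemma~\ref{L:coercive} shows that $m-p$ and $m-q$ belong to $L^2$ at $\tau=0$, for both spectral parameters. Hence
\[
|Y_\kappa(m)|\lesssim\kappa|a_\kappa-m|+|J^{1/2}m|\in L^2.
\]
By \eqref{flow disp} and \eqref{p Lip}, the functions $p_\kappa-q_\kappa$ and $p_\vk-q_\vk$ remain bounded in $L^2$, locally uniformly in $\tau$. So does $\mathfrak j$. Let $\chi$ be a smooth cutoff that equals one near the origin and decreases in $|x|$. Then
\[
\frac d{d\tau}\int\rho_\vk(x)\chi(x/R)\,dx=O(R^{-1/2}),
\]
and the claim follows by monotone convergence as $R\to\infty$.

The same argument shows that $\alpha(\kappa)$ is constant. By Lemma~\ref{L:coercive}, for both parameters we then have $\beta\leq\frac12\delta_1$ and so $\osc\leq\frac12\delta_0$ throughout the interval. As $Y_\kappa$ is bounded and \eqref{osc Lip} holds, the interval has no finite endpoint. The admissibility of $Q^*$ follows from \eqref{alpha norm}.
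\end{proof}

\section{Commutation with weak solutions}\label{S:5}

\begin{prop}\label{P:commute}
Let $m$ be an admissible weak solution on a compact interval $I$, with $m(I)\subset\B_K$. For every $\kappa\geq K$ and $\tau\in\R$, the curve $t\mapsto\Psi_\kappa^\tau m(t)$ is a weak solution on $I$.
\end{prop}

\begin{proof}
Fix $\kappa$ and $T>0$, and let $|\tau|\leq T$. Implicit constants may depend on $\kappa$ and $T$. Let $m^\eps$ and $j^\eps$ be as in Lemma~\ref{L:moll}, so that
\begin{equation}\label{moll eq}
\p_tm^\eps=(j^\eps)'-\eta_\eps*(m\times Jm).
\end{equation}

\step{Step 1: The mollified solution.}
By \eqref{moll eq}, $m^\eps$ is Lipschitz from $I$ to $W^{1,\infty}$ for each $\eps$. By \eqref{moll conv}, $m^\eps(t)-m(t)\to0$ in $H^{1/2}$, uniformly on $I$. Thus $m$ is continuous in the norm $\sup_x\|\cdot\|_{H^{1/2}(x,x+1)}$. It follows that $j^\eps\in C(I;W^{k,\infty})$ and $m^\eps\in C^1(I;W^{k,\infty})$ for every $k$.

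We have $\osc_\kappa(\Psi_\kappa^\tau m(t))\leq\frac12\delta_0$ by Proposition~\ref{P:flow}. In view of \eqref{osc Lip} and \eqref{flow Lip}, a continuity argument shows that for small $\eps$,
\[
M(\tau,t):=\Psi_\kappa^\tau m^\eps(t)
\]
exists in $\Op_\kappa$ for all $|\tau|\leq T$ and $t\in I$. Moreover, $M-\Psi_\kappa^\tau m\to0$ in $L^2$, uniformly, as $\eps\to0$. Applying \eqref{flow Lip} to translates gives
\[
\|M(\cdot+y)-M\|_{L^2}\lesssim\|m(\cdot+y)-m\|_{L^2},
\]
and the same bound holds for $\Psi^\tau_\kappa m$. By \eqref{Gagliardo} and admissibility, we conclude that
\begin{equation}\label{M conv}
\sup_{|\tau|\leq T,\ t\in I}\|M(\tau,t)-\Psi_\kappa^\tau m(t)\|_{H^{1/2}}\to0\qtq{as}\eps\to0.
\end{equation}

From now on, $n=a+ib$ is the vector \eqref{n def} associated to $M$, and $h:=Wa$. The maps $\Psi^\tau_\kappa$ and $m\mapsto n$ are smooth on $L^\infty$ and commute with translations. Hence $M$, $n$, and all their spatial derivatives are $C^1$ functions of $(\tau,t)$ with values in $L^\infty$. This justifies the computations below.

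\step{Step 2: The defects.}
Recall that $\p_\tau M=M\times h$. Define $j(\tau,t,x)$ by the linear equation
\[
\p_\tau j=j\times h-h',\qquad j|_{\tau=0}=j^\eps,
\]
and set
\[
r_1:=\p_tM-j'+M\times JM,\qquad r_2:=M'+M\times j,\qquad r_3:=j-M\times M'.
\]
By \eqref{moll eq} and Lemma~\ref{L:moll}, at $\tau=0$ these functions have $L^1$ norm $\lesssim\omega(\eps^{-1};m(t))$. The same bound holds for $1-|M|^2$, which is independent of $\tau$.

Consider the Lax pair $U:=iWM$ and $V:=iWj+\hW M$. By \eqref{I12} and \eqref{I3}, its curvature is
\[
\p_tU-V'+U\times V=iWr_1-\hW r_2 .
\]
Let $z:=\p_tn-V\times n$. Since $n\cdot n=1$, we have $z\cdot n=0$. Since $n'=U\times n$, the identity \eqref{Jacobi} gives
\[
z'=U\times z+(iWr_1-\hW r_2)\times n.
\]
Lemma~\ref{L:dich} therefore yields
\begin{equation}\label{z bound}
|z|\lesssim k_\kappa*(|r_1|+|r_2|).
\end{equation}

\step{Step 3: Evolution of the defects.}
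We claim that
\begin{equation}\label{defects}
\begin{aligned}
\p_\tau r_1&=r_1\times h-r_2\times\hW b+M\times W\Re z,\\
\p_\tau r_2&=r_2\times h,\\
\p_\tau r_3&=r_3\times h-(1-|M|^2)h'.
\end{aligned}
\end{equation}
By \eqref{Jacobi},
\[
\p_\tau r_2=M'\times h+M\times h'+(M\times j)\times h-M\times h'=r_2\times h,
\]
and similarly,
\[
\p_\tau r_3=r_3\times h-h'-M\times(M\times h').
\]
As $h'=-M\times\hW b$ is orthogonal to $M$, this gives the third identity.

For the first identity, we differentiate and use \eqref{Jacobi} to obtain
\[
\p_\tau r_1=r_1\times h+M\times\bigl[J(M\times h)+h\times JM\bigr]+M\times\p_th-j\times h'+h''.
\]
The terms after $r_1\times h$ are linear in $h=\Re(Wn)$, with real coefficients. We may therefore compute them with $Wn$ in place of $h$ and take the real part. By \eqref{n eq} and \eqref{I12},
\begin{align*}
Wn'&=iM\times\hW n,\\
Wn''&=iM'\times\hW n-M\times\hW(WM\times n),\\
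W\p_tn&=ij\times\hW n+W(\hW M\times n)+Wz.
\end{align*}
The terms containing $j$ or $M'$ add up to
\[
i\bigl[M\times(j\times\hW n)-j\times(M\times\hW n)+M'\times\hW n\bigr]=ir_2\times\hW n .
\]
The remaining terms are $M\times Wz$ and
\[
M\times\bigl[W(\hW M\times n)-\hW(WM\times n)+J(M\times Wn)+Wn\times JM\bigr],
\]
and the latter vanishes by \eqref{I4}. This proves \eqref{defects}.

\step{Step 4: Passage to the limit.}
The functions $M$, $h$, $h'$, and $b$ are bounded independently of $\eps$. Thus \eqref{defects}, \eqref{z bound}, and \eqref{Gronwall} give
\[
\sum_{i=1}^3\|r_i(\tau,t)\|_{L^1}\lesssim\omega(\eps^{-1};m(t)),
\]
which tends to zero uniformly on $I$. By the definitions of $r_1$ and $r_3$,
\[
\p_tM=F(M)+r_1+r_3'.
\]
Using \eqref{M conv}, we may send $\eps\to0$ in the sense of distributions, and so $\Psi^\tau_\kappa m$ solves \eqref{LL}. It is bounded in $\X^{1/2}$ by Proposition~\ref{P:flow} and continuous into $L^2_\loc$ by \eqref{flow Lip}.
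\end{proof}

\section{Convergence of the difference flows}\label{S:6}

\begin{lem}\label{L:fields}
If $Q$ is admissible, then for every test function $\varphi$,
\[
\lim_{\kappa\to\infty}\ \sup_{m\in Q}\bigl|\langle\varphi,\kappa Y_\kappa(m)-F(m)\rangle\bigr|=0.
\]
\end{lem}

\begin{proof}
Take $\kappa$ so large that $Q\subset\B_\kappa$. By Lemma~\ref{L:coercive}, $\|\rho+\tilde\rho\|_{L^1}\lesssim\omega(\kappa;m)$, which tends to zero uniformly on $Q$.

Let $R:=\kappa(W-\kappa)=-\frac12J+O(\kappa^{-2})$. As $b'=Wm\times a$, we have
\[
\kappa Y_\kappa(m)-\kappa b'=m\times Ra-Rm\times a=-m\times Jm+O\bigl(|a-m|+\kappa^{-2}\bigr).
\]
By \eqref{rho}, $\|a-m\|_{L^2}^2\lesssim\kappa^{-1}\omega(\kappa;m)$. It thus remains to show that $\kappa b\to\jj(m)$ as distributions, uniformly on $Q$.

Adding the equations for $p$ and $q$ gives $\kappa(q-p)=p'+q'-\rho p+\tilde\rho q$. Taking the cross product with $p$, we get
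\[
\kappa\,p\times q=p\times p'+q\times q'+(p-q)\times q'+\tilde\rho\,p\times q .
\]
Also, $\frac2{1+p\cdot q}=1+O(|p-q|^2)$. By \eqref{rho} and \eqref{p'}, it follows that
\[
|2\kappa b-\jj(p)-\jj(q)|\lesssim\kappa|p-q|^2+|p-q||q'|+\tilde\rho\lesssim\rho+\tilde\rho .
\]
Finally, splitting frequencies at $|\xi|=\kappa$, we find that
\[
\|p-m\|_{H^{1/2}}^2\lesssim\kappa\|p-m\|_{L^2}^2+\kappa^{-1}\|p'\|_{L^2}^2+\|m'\|_{H^{-1/2}_\kappa}^2\lesssim\omega(\kappa;m),
\]
and likewise for $q$. Hence $\jj(p)$ and $\jj(q)$ converge to $\jj(m)$ as distributions, uniformly on $Q$.
\end{proof}

\begin{prop}\label{P:diff}
Let $m$ be an admissible weak solution on a compact interval $I\ni0$. For each $t\in I$,
\[
m(t)=\lim_{\kappa\to\infty}\Psi_\kappa^{\kappa t}m(0)\quad\text{in }L^2_\loc.
\]
In particular, an admissible weak solution is determined by its initial data.
\end{prop}

\begin{proof}
Choose $K$ so that $Q:=m(I)\subset\B_K$, and let $\kappa\geq K$. The map $(\tau,t)\mapsto\Psi_\kappa^\tau m(t)$ takes values in the admissible set $Q^*$. It is continuous into $L^2_\loc$ by \eqref{flow Lip}, and hence into $H^{1/2}_\loc$.

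Let $G(\tau,t):=\langle\varphi,\Psi_\kappa^\tau m(t)\rangle$. By \eqref{flow} and Proposition~\ref{P:commute},
\[
\p_\tau G=\langle\varphi,Y_\kappa(\Psi_\kappa^\tau m(t))\rangle\qtq{and}\p_tG=\langle\varphi,F(\Psi_\kappa^\tau m(t))\rangle .
\]
Both derivatives are continuous, so $G$ is $C^1$. Differentiating $t'\mapsto G(\kappa(t-t'),t')$ and integrating from $0$ to $t$, we obtain
\[
\bigl|\langle\varphi,m(t)-\Psi_\kappa^{\kappa t}m(0)\rangle\bigr|\leq|t|\sup_{w\in Q^*}\bigl|\langle\varphi,F(w)-\kappa Y_\kappa(w)\rangle\bigr|.
\]
The right-hand side tends to zero by Lemma~\ref{L:fields}. On $Q^*$, convergence as distributions is equivalent to convergence in $L^2_\loc$.
\end{proof}

\section{Tightness}\label{S:7}

So far, all convergence has been local in space. The positivity of $\rho$ allows us to detect any loss at infinity with a single conserved quantity.

\begin{lem}\label{L:tight}
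Suppose that $m_k,m\in\B_K$ and $m_k\to m$ in $L^2_\loc$. The following are equivalent:
\begin{enumerate}
\item $\alpha(K;m_k)\to\alpha(K;m)$;
\item $m_k'\to m'$ in $H^{-1}(\M)$ and $J^{1/2}m_k\to J^{1/2}m$ in $L^2(\M)$.
\end{enumerate}
\end{lem}

\begin{proof}
We take $\kappa=K$. By \eqref{p Lip}, $p_k\to p$ locally uniformly. Hence $m_k-p_k$, $p_k'$, $J^{1/2}m_k$, and $\rho_k$ all converge in $L^2_\loc$. On the circle, both statements therefore hold.

On the line, since $\rho_k\geq0$, statement (1) is equivalent to
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_k\int_{|x|>R}\rho_k\,dx=0.
\end{equation}
If \eqref{tight} holds, then \eqref{rho} and \eqref{p'} show that $m_k-p_k$, $p_k'$, and $J^{1/2}m_k$ converge in $L^2(\R)$. This gives (2), because $m_k'=(m_k-p_k)'+p_k'$.

Conversely, $m-g_0$ and $g_0'$ are the images of $m'$ under bounded operators from $H^{-1}$ to $L^2$. Thus (2) implies that the right-hand side of \eqref{majorant} for $m_k$ converges in $L^2(\R)$, which yields \eqref{tight}.
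\end{proof}

\section{Well-posedness}\label{S:8}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:uniq}]
The solutions in Theorem~\ref{T:uniq} are admissible, as is any weak solution in $C(\R;\X^s)$. All uniqueness claims therefore follow from Proposition~\ref{P:diff}, once we have constructed solutions with the stated properties.

\step{Existence.}
Let $m_0\in\X^{1/2}$, choose $K$ so that $m_0\in\B_K$, and let $Q=\{m_0\}$. The curves $m_\kappa(t):=\Psi_\kappa^{\kappa t}m_0$ lie in the admissible set $Q^*$. By Lemma~\ref{L:fields}, for every $\varphi$,
\[
\frac d{dt}\langle\varphi,m_\kappa(t)\rangle=\langle\varphi,F(m_\kappa(t))\rangle+o(1)\qtq{as}\kappa\to\infty,
\]
uniformly in $t$, and the right-hand side is bounded. The closure of $Q^*$ is compact in $H^{1/2}_\loc$, and its topology is that of distributions. By the Arzel\`a--Ascoli theorem, $m_\kappa$ converges in $H^{1/2}_\loc$ along a sequence $\kappa\to\infty$, locally uniformly in time. The limit $m$ is a global admissible weak solution with $m(0)=m_0$.

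\step{Conservation laws.}
Since $\B_K$ is closed and $\alpha$ is lower semicontinuous, we have $m(t)\in\B_K$ and $\alpha(\vk;m(t))\leq\alpha(\vk;m_0)$ for all $\vk\geq K$. By uniqueness, $m(t+\cdot)$ is the solution that we have just constructed from the data $m(t)$. This gives the reverse inequality, and so
\begin{equation}\label{conserved}
\alpha(\vk;m(t))=\alpha(\vk;m_0)\qtq{for all}\vk\geq K\text{ and }t\in\R.
\end{equation}
For $\frac12\leq s<1$, it follows from \eqref{alpha norm} that
\begin{equation}\label{apriori}
\omega_s(L;m(t))\lesssim\omega_s(L;m_0)\qtq{for all}L\geq K\text{ and }t\in\R.
\end{equation}
If $m_0\in\X^1$, then \eqref{conserved} and Lemmas~\ref{L:coercive} and~\ref{L:energy} show that $\vk\beta(\vk;m(t))$ is bounded as $\vk\to\infty$. Hence $m(t)\in\X^1$, and Lemma~\ref{L:energy} then gives $H(m(t))=H(m_0)$. In all cases, data in $\X^s$ have orbits that are bounded in $\X^s$.

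\step{Continuity.}
Suppose that $m_k(0)\to m(0)$ in $\X^s$ and $t_k\to t$. These initial data form an admissible set, which lies in some $\B_K$. By \eqref{apriori} with $s=\frac12$, the union of their orbits is also admissible. Arguing by Arzel\`a--Ascoli as above, every subsequence of the solutions $m_k$ has a further subsequence converging to an admissible weak solution with data $m(0)$. By uniqueness, this limit is $m$. Thus $m_k(t_k)\to m(t)$ in $L^2_\loc$.

By \eqref{conserved} and Lemma~\ref{L:tight},
\[
\alpha(K;m_k(t_k))=\alpha(K;m_k(0))\to\alpha(K;m(0))=\alpha(K;m(t)).
\]
A second application of Lemma~\ref{L:tight} shows that $m_k'(t_k)\to m'(t)$ in $H^{-1}$ and that $J^{1/2}m_k(t_k)\to J^{1/2}m(t)$ in $L^2$.

If $s<1$, then $\sup_k\omega_s(L;m_k(0))\to0$ as $L\to\infty$, because the data converge in $\X^s$. By \eqref{apriori}, the frequencies $|\xi|>L$ of $m_k'(t_k)$ are then uniformly small in $H^{s-1}$. Hence $m_k'(t_k)\to m'(t)$ in $H^{s-1}$.

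If $s=1$, conservation of energy gives $\|m_k'(t_k)\|_{L^2}\to\|m'(t)\|_{L^2}$, so $m_k'(t_k)\to m'(t)$ in $L^2$.

This proves joint continuity, and in particular that $m\in C(\R;\X^s)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:bf}]
Let $m$ be the solution of \eqref{LL} with $m(0)=\gamma_0'$, and define the distribution
\[
\gamma(t):=\gamma_0+\int_0^t\jj(m(t'))\,dt'.
\]
By \eqref{LL}, $\gamma'(t)=m(t)$. Thus $\gamma$ is $1$-Lipschitz in $x$. As it is continuous in $t$ with values in distributions, it is jointly continuous, and it solves the binormal flow by construction. Conversely, the derivative of any solution in the stated class is a weak solution of \eqref{LL} in $C(\R;\X^{1/2})$. It therefore equals $m$, and so the solution is given by the formula above. Closed curves of any length are reduced to length one by scaling.
\end{proof}

\end{document}
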